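# Exponential law for the transmission of a nonlinear Schrödinger soliton through a high potential step

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a soliton of the one-dimensional nonlinear Schrödinger equation, with amplitude $a$ and velocity $v$, which hits a potential step of height $V_0$. Simulations by Frauenkron indicated that the transmission coefficients decay exponentially with $V_0$, and a derivation was left open. We prove this law and find its rate. For all $a,v>0$, the mass, momentum and energy transmitted as $t\to\infty$ are each equal to $\exp[-\pi V_0/(av)+O(V_0^{1-\eta})]$ for some $\eta>0$. The transmitted wave contains no soliton. The proof reduces the scattering problem to equations at the interface and solves them for complex times.

*Keywords:* Nonlinear Schrödinger equation, Solitons, Potential step, Transmission coefficients, Exponential asymptotics

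## 1 Introduction

The nonlinear Schrödinger equation (NLSE) was solved by inverse scattering in 1972 [1]. Its solitons describe light pulses, self-trapped beams and matter waves. In applications they meet inhomogeneities, which in general destroy integrability [2]. The simplest inhomogeneity is a step between two regions of constant potential.

Nogami and Toyama [3] showed that a soliton bounces off an infinitely high step without breaking. This case can be solved by a method of images [4]. Frauenkron and Grassberger [5] found numerically that a finite step typically splits the soliton. Frauenkron [6] then observed that the transmitted mass, momentum and energy all decay exponentially with the height of the step. He fitted the exponentials by hand and posed the problem of deriving them.

Later rigorous work has mainly treated slowly varying potentials [7] and fast solitons [8–10]. These results hold on finite time intervals and have algebraic errors, so they cannot detect an exponentially small transmitted wave. For localized barriers, Stone and Hogan [11] recently described intermediate velocities as open even for finite times. To our knowledge, the law observed in [6] has not been derived.

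The purpose of this paper is to prove it, with matching upper and lower bounds, for every soliton and in the limit $t\to\infty$. We use the fact that the equation is integrable on each side of the step.

Several ingredients come from earlier work. The constraint which the Lax pair puts on boundary values is the global relation of Fokas [12]. It was turned into a nonlinear Volterra system in [13], and closed equations for half-line spectral data appear in [14]. The decay of Neumann data was studied in [15], and half-lines were coupled through their global relations in [16]. Continuation to complex time is a standard tool for the splitting of separatrices [17]. The new steps are the solution of the coupled relations for all times in a complex domain, and a lower bound which does not require computing a Stokes constant.

Section 2 states the result. In Sec. 3 we determine the wave at the interface, and in Sec. 4 we deduce the transmission coefficients. Section 5 is a summary. The incoming solution is constructed in the appendix.

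## 2 The incoming soliton and the main result

We consider
$$i\Psi_t=-\tfrac12\Psi_{xx}-|\Psi|^2\Psi+V(x)\Psi, \tag{1}$$
where $V=V_-=0$ in region $I$ ($x<0$) and $V=V_+=V_0>0$ in region $II$ ($x>0$). Fix $a,v>0$ and put
$$b=av,\quad k_1=v+ia,\quad \omega_1=\tfrac12k_1^2=\omega_0+ib,\quad \sigma=\frac{\pi}{2b},\quad \kappa=\sqrt{2V_0}.$$
For $\operatorname{Im}\omega\ge0$ define
$$k_-(\omega)=\sqrt{2\omega},\qquad k_+(\omega)=-\sqrt{2(\omega-V_0)},$$
with both roots in the closed first quadrant. The free soliton is
$$S(x,t)=a\operatorname{sech}[a(x-vt-x_1)]\,e^{i(vx-\omega_0t+\vartheta)}.$$
Shifting time and phase, we may assume $2ae^{ax_1+i\vartheta}=c_0:=2b/(ik_1)$.

**Proposition 1.** *Equation (1) has exactly one solution $\Psi\in C(\mathbb R;H^1)$ for which $\|\Psi-S\|_{H^1}$ decays exponentially as $t\to-\infty$. It is real analytic in $t$ with values in $H^2(\mathbb R)$ and in every $H^j(\mathbb R_\pm)$. It is continuous in $L^1$, and $\|\Psi-S\|_{L^1}\to0$ as $t\to-\infty$. In this limit the traces $g=\Psi(0,t)$ and $h=\Psi_x(0,t)$ satisfy, with all derivatives,*
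$$(g,h)=(g_1,h_1)e^{-i\omega_1t}+O(e^{2bt}),\qquad h_1+ik_-(\omega_1)g_1=4b,\quad h_1+ik_+(\omega_1)g_1=0. \tag{2}$$

For this solution, the transmitted mass, momentum and energy are
$$(N_{II},P_{II},E_{II})=\lim_{t\to\infty}\int_0^\infty\Big(|\Psi|^2,\ \operatorname{Im}\bar\Psi\Psi_x,\ \tfrac12|\Psi_x|^2-\tfrac12|\Psi|^4+V_0|\Psi|^2\Big)dx. \tag{3}$$
The coefficients $T_N,T_P,T_E$ of [6] are obtained by dividing by the incoming values, which do not depend on $V_0$.

**Theorem.** *For all $a,v>0$ there are $\eta,C,V_*>0$ such that for $V_0\ge V_*$ the limits (3) exist and are positive, and*
$$\left|\log X+\frac{\pi V_0}{av}\right|\le CV_0^{1-\eta}\qquad\text{for }X=N_{II},\,P_{II},\,E_{II}. \tag{4}$$
*No soliton is transmitted: the Zakharov–Shabat operator with potential $\Psi(\cdot,t)1_{x>0}$ has no eigenvalue at any time.*

The rate has a simple interpretation. At a hard wall, $g=0$ and $h$ equals
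$$h_0(t)=2b\,e^{-i\omega_0t}\operatorname{sech}bt. \tag{5}$$
Only frequencies above $V_0$ propagate in region $II$, and the poles of $h_0$ at $t=\pm i\sigma$ give them amplitudes of order $e^{-\sigma V_0}$. The corrections to (5) are far larger than this, so we must control them near the poles and for all later times.

## 3 The wave at the interface

### 3.1 The Lax pair

Write $\tilde f(t)=\overline{f(\bar t)}$. Let $J^\mp(x,t,k)$ be the Jost solutions of
$$J_x=\begin{pmatrix}ik&\Psi\\-\bar\Psi&0\end{pmatrix}J \tag{6}$$
which tend to $(0,1)^T$ as $x\to\mp\infty$. They are bounded and holomorphic for $\pm\operatorname{Im}k>0$, continuous up to the real axis, and tend to $(0,1)^T$ as $k\to\infty$. They depend continuously on $\Psi\in L^1$, uniformly in $k$.

From now on they are evaluated at $x=0$. With $\omega=V_\mp+k^2/2$, the time part of the Lax pair gives
$$J_t=\left[\begin{pmatrix}-i\omega&0\\0&0\end{pmatrix}+Q\right]J,\qquad Q=\begin{pmatrix}\frac i2g\tilde g&B\\G&-\frac i2g\tilde g\end{pmatrix}, \tag{7}$$
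where $B=\frac i2(h+ikg)$ and $G=\frac i2(\tilde h-ik\tilde g)$. The ratio $m=J_1/J_2$ obeys
$$m_t+i\omega m=B+ig\tilde gm-Gm^2. \tag{8}$$

For the potential $S$, the left Jost solution is $(iS,\;k-v-ia\tanh[a(x-vt-x_1)])^T/(k-\bar k_1)$. Hence, as $t\to-\infty$,
$$J^-\to\Big(0,\frac{k-k_1}{k-\bar k_1}\Big)^T,\qquad J^+\to(0,1)^T. \tag{9}$$

### 3.2 Function spaces

Let $\delta=V_0^{-\gamma}$ with $0<\gamma<1$, and let
$$\Omega=\{|\operatorname{Im}t|<2\sigma\}\setminus\{\operatorname{Re}t\ge-\delta,\ \big||\operatorname{Im}t|-\sigma\big|\le\delta\}.$$
If $t\in\Omega$, then $\bar t\in\Omega$ and $t-\tau\in\Omega$ for $\tau>0$.

The letter $M$ denotes quantities $C\delta^{-K}$, where $C$ and $K$ depend only on $a,v$ and may change from line to line. Finitely many occur. We fix $\gamma$ so small that $M\kappa^{-1/2}\to0$ for each of them, and take $V_0$ large.

**Symbols.** Let $\mathcal W$ be the Wiener algebra of functions $c+\int e^{i\omega s}q(s)\,ds$, with norm $\|\cdot\|=|c|+\|q\|_{L^1}$. Let $\mathcal A$ be the subalgebra where $q=0$ for $s<0$. It consists of the elements of $\mathcal W$ with a bounded holomorphic extension to $\operatorname{Im}\omega>0$. Substituting $D=i\partial_t$ for $\omega$ turns such an element into the causal operator $f\mapsto cf+q*f$.

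With $\mu=1/[i(k_--k_+)]$ we have
$$\kappa\|\mu\|+\|k_\pm\mu\|+\kappa\Big\|\frac{\kappa\mu+1}{k_-}\Big\|+\Big\|\frac{k_-}{\omega+i}\Big\|+\frac1\kappa\Big\|\frac{k_+}{\omega+i}\Big\|\le C. \tag{10}$$
Indeed, each of these functions is smooth in the local square-root variable at $0$, $V_0$ and $\infty$, and smooth elsewhere. After the value at such a point is subtracted, the dyadic pieces have norms $O(2^{-j/2})$. So the functions lie in $\mathcal A$. The first three bounds follow by scaling, and the last from $k_++k_-=i\kappa^2\mu$. We define $k_\pm(D)$ through the factorization $k_\pm=\frac{k_\pm}{\omega+i}(\omega+i)$.

**Norms.** Put $w(t)=\min(1,e^{3b\operatorname{Re}t/4})$. For holomorphic $f$ on $\Omega$ with values in $\mathbb C$ or $\mathcal W$, define
$$[f]_j=\sup_\Omega w^{-j}\int_0^\infty\|f(t-\tau)\|\,d\tau,\qquad \|f\|_j=[f]_j+[f_t]_j,$$
$$\langle f\rangle_j=\sup_\Omega w^{-j}\Big(\|f(t)\|+\int_0^1\|f_t(t-\tau)\|\,d\tau\Big),\qquad \{f\}_j=\langle f\rangle_j+\sup_\Omega w^{-j}\|\omega f(t)\|.$$
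Summing over unit intervals gives
$$\|fy\|_{i+j}\le C\|f\|_i\langle y\rangle_j. \tag{11}$$

**Integration in time.** For $X=c(t)+\int e^{i\omega s}q(t,s)\,ds$, let
$$\mathcal IX(t)=\int_0^\infty e^{-i\omega\tau}X(t-\tau)\,d\tau.$$
This is the solution of $y_t+i\omega y=X$ which vanishes at $-\infty$. Its kernel is $c(t+s)1_{s<0}+\int_0^\infty q(t-\tau,s+\tau)\,d\tau$. If $X$ has values in $\mathcal A$, the kernel for $s<0$ equals $\mathcal TX(t+s)$, where
$$\mathcal TX(t)=c(t)+\int_0^\infty q(t-\tau,\tau)\,d\tau.$$
For such $X$ we obtain the global relation in the form
$$\mathcal IX\text{ has values in }\mathcal A\iff\mathcal TX=0. \tag{12}$$

The function $\mathcal PX=\mathcal I(X-\mathcal TX)$ is the part of $\mathcal IX$ with $s>0$. The kernels show that $\|\mathcal IX(t)\|$ and $\|\mathcal PX(t)\|$ are at most $\int_0^\infty\|X(t-\tau)\|\,d\tau$. They also show that $\mathcal T(\lambda X)=\lambda(D)\mathcal TX$ for $\lambda\in\mathcal A$.

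These operators commute with translations in $t$, so they commute with $\partial_t$ and preserve holomorphy. Using the differential equation to bound $\omega\mathcal IX$, we get
$$[\mathcal TX]_j\le[X]_j,\qquad \|\mathcal TX\|_j+\{\mathcal IX\}_j+\{\mathcal PX\}_j\le C\|X\|_j. \tag{13}$$

**The unbounded term.** The term $kg$ in $B$ is not in $\mathcal W$ and must be removed. We have $k_\pm=c_\pm\int_0^\infty(e^{i(\omega-V_\pm)s}-1)s^{-3/2}ds$ with $c_\pm=\pm e^{i\pi/4}/\sqrt{2\pi}$. Set
$$\theta_\pm[g]=-\frac{c_\pm}2\int_0^\infty\!\!\int_0^\infty e^{i\omega s}\frac{e^{-iV_\pm(s+\tau)}}{(s+\tau)^{3/2}}\,g(t-\tau)\,d\tau\,ds.$$
For $g=e^{-i\nu t}$ with $\operatorname{Im}\nu>0$, this equals $ig/(k_\pm(\omega)+k_\pm(\nu))$. By superposition, for either sign,
$$\theta_t+i\omega\theta=-\tfrac12\big(kg-k(D)g\big),\qquad k\theta[g]=ig-\theta[k(D)g]. \tag{14}$$
Since $\|\theta(t)\|\le C\int_0^\infty|g(t-\tau)|\tau^{-1/2}d\tau$, it follows that
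$$\langle\theta\rangle_j\le C\|g\|_j,\qquad \langle k\theta\rangle_j\le C\big(\|g\|_j+\|k(D)g\|_j\big). \tag{15}$$

### 3.3 Equations at the interface

We use $F_\pm=h+ik_\pm(D)g$ as unknowns. They determine the traces by
$$g=\mu(D)(F_--F_+),\qquad h=F_--ik_-(D)g. \tag{16}$$

In region $I$, take $k=k_-$ and $\theta=\theta_-$, and put
$$(\phi,\psi)=\frac{k+k_1}{k+\bar k_1}\exp\Big(\int_{-\infty}^t\big(G\theta-\tfrac i2g\tilde g\big)dt'\Big)\,(J_1^--\theta J_2^-,\ J_2^-). \tag{17}$$
By (7) and (14),
$$\phi_t+i\omega\phi=(\tfrac i2F_-+A_0)\psi,\qquad \psi_t=G\phi-A_1\psi, \tag{18}$$
where $A_0=ig\tilde g\theta-G\theta^2$ and $A_1=ig\tilde g-2G\theta$. By (9), $(\phi,\psi)$ tends to $\big(0,\frac{\omega-\omega_1}{\omega-\bar\omega_1}\big)$ as $t\to-\infty$.

In region $II$, take $k=k_+$ and $\theta=\theta_+$, and put $n=J_1^+/J_2^+-\theta$. Then
$$n_t+i\omega n=\tfrac i2F_++Y,\qquad Y=ig\tilde g(\theta+n)-G(\theta+n)^2. \tag{19}$$
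The requirement that $\phi,\psi,n$ have values in $\mathcal A$ closes the system.

### 3.4 The hard wall

Let $\lambda=i/(\omega-\bar\omega_1)\in\mathcal A$, so that $\lambda(D)=(\partial_t+i\bar\omega_1)^{-1}$. For $g=0$ and $F_-=h_0$, substitution shows that (18) is solved, with the correct limit at $-\infty$, by
$$\phi_0=\alpha\lambda,\quad \psi_0=1+\beta\lambda,\qquad \alpha=-\tfrac i2h_0,\quad \beta=b(\tanh bt-1).$$
We have $\|h_0\|_1+\{\phi_0\}_1+\langle\psi_0\rangle_0\le M$ and $[h_0]_0\le C\log(1/\delta)$. We now invert the linearization at this solution.

**Lemma 2.** *Let $R_1,R_2$ have values in $\mathcal A$, with $\|R_1\|_2+[R_2]_2<\infty$. The system*
$$\xi_t+i\omega\xi=\tfrac i2(f\psi_0+h_0\chi)+R_1,\qquad \chi_t=\tfrac i2(\tilde f\phi_0+\tilde h_0\xi)+R_2 \tag{20}$$
*has exactly one solution with $f$ scalar, $\xi,\chi$ valued in $\mathcal A$, and $\|f\|_2+\{\xi\}_2+\langle\chi\rangle_2<\infty$. This sum is at most $M(\|R_1\|_2+[R_2]_2)$.*

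*Proof.* For any solution, the Wronskian $W=\xi\psi_0-\chi\phi_0$ satisfies
$$W_t+i\omega W=\tfrac i2(f\psi_0^2-\tilde f\phi_0^2)+R_1\psi_0-R_2\phi_0. \tag{21}$$
By (12), $f$ solves the closed equation
$$f+\lambda(D)(2\beta f)+\lambda(D)^2(\beta^2f-\alpha^2\tilde f)=\rho:=2i\mathcal T(R_1\psi_0)-2i\lambda(D)\mathcal T(\alpha R_2). \tag{22}$$
As $\lambda(D)$ gains a derivative, $\|\rho\|_2\le M(\|R_1\|_2+[R_2]_2)$. Equation (22) is equivalent to $f=\rho-y_1$ together with
$$y_1'+i\bar\omega_1y_1=2\beta f+y_2,\qquad y_2'+i\bar\omega_1y_2=\beta^2f-\alpha^2\tilde f.$$
With their conjugates, these form a linear differential system for $y=(y_1,y_2,\tilde y_1,\tilde y_2)$.

The matrix of this system converges exponentially as $\operatorname{Re}t\to\mp\infty$. All eigenvalues of the limit have real part $b$ at $-\infty$, and real part $-b$ at $+\infty$. At a small distance $d$ from $\pm i\sigma$ we have $\alpha,\beta=O(1/d)$. For a homogeneous solution, $|y_1|+|\tilde y_1|+d(|y_2|+|\tilde y_2|)$ therefore has logarithmic derivative $O(1/d)$ there. This integrates to $O(\log(1/\delta))$.

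Hence the propagator from $t-\tau$ to $t$ is bounded by $Me^{-b\tau/4}w(t)^2/w(t-\tau)^2$. Duhamel's formula gives a unique solution $y=O(w^2)$, and $\|f\|_2\le M\|\rho\|_2$.

Given this $f$, let $X$ be the right side of the first equation in (20). Solve $\xi=\mathcal PX$ together with the second equation integrated from $-\infty$. This is a Volterra system with kernel bounded by $|h_0|+|\tilde h_0|$, so its Gronwall factor is $\exp(C[h_0]_0)\le M$. That bounds $\sup w^{-2}(\|\xi\|+\|\chi\|)$. The second equation then bounds $\langle\chi\rangle_2$, and (11) and (13) bound $\{\xi\}_2$.

It remains to show that $\varepsilon=\mathcal TX$ vanishes. The functions just constructed satisfy (21) with the extra term $-\varepsilon\psi_0$. By (12) and (22), $\mathcal T(\varepsilon\psi_0)=0$, which gives $\varepsilon'+(i\bar\omega_1+\beta)\varepsilon=0$. Thus $\varepsilon$ is a multiple of $h_0$. Since $\varepsilon=O(e^{3b\operatorname{Re}t/2})$ at $-\infty$, it is zero. ∎

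### 3.5 The high step

**Proposition 3.** *For large $V_0$, the traces $g,h$ extend holomorphically to $\Omega$, and*
$$\|h\|_0+\kappa\|g\|_0\le M,\qquad [h-h_0]_0+[\kappa g+h_0]_0\le C\kappa^{-1/2}. \tag{23}$$
*For real $k\le0$, $J_1^+/J_2^+\to0$ as $t\to+\infty$.*

*Proof. Step 1: a fixed point.* Write $F_-=h_0+f$, $\phi=\phi_0+\xi$ and $\psi=\psi_0+\chi$. Let
$$U=(f,\xi,\chi,F_+,n),\qquad |U|=\|f\|_2+\{\xi\}_2+\langle\chi\rangle_2+\|F_+\|_2+\{n\}_2,$$
and define $g,h$ by (16). Then (18) becomes (20) with
$$R_1=\tfrac i2f\chi+A_0\psi,\qquad R_2=\tfrac i2\tilde f\xi+\tfrac i2(\tilde h-\tilde F_-)\phi+\tfrac12\tilde g\,k_-\phi-A_1\psi.$$
Define $\Gamma U$ by applying Lemma 2 to these $R_1,R_2$, and by taking $2i\mathcal TY$ and $\mathcal PY$ as the last two components. By (12), the fixed points of $\Gamma$ are exactly the solutions of (18) and (19) with values in $\mathcal A$ and $|U|<\infty$.

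For $|U|\le1$, (10) and (15) give
$$\|g\|_1+\langle\theta_\pm\rangle_1+[h-F_-]_1\le M/\kappa,\qquad \|h\|_1+\langle k_\pm\theta_\pm\rangle_1\le M.$$
By (11), $\|G\theta\|_2\le M/\kappa$ in both regions, and so $\|A_0\|_2+\|A_1\|_2\le M/\kappa$. By (10), $\|k_-\phi\|\le Mw$ and $\|k_+n\|\le C\kappa|U|w^2$. Since $(k_+n^2)_t=2(k_+n)n_t$, we get $\|Gn^2\|_2\le M|U|^2$. Every other term of $Y$ contains $g\tilde g$ or $G\theta$. Altogether,
$$|\Gamma U|\le M\big(\|R_1\|_2+[R_2]_2+\|Y\|_2\big)\le M(\kappa^{-1}+|U|^2).$$

The map $\Gamma$ is a real polynomial of fixed degree, bounded by $M/\kappa$ for $|U|\le2\kappa^{-1/2}$. By Markov's inequality along lines, its Lipschitz constant on $|U|\le\kappa^{-1/2}$ is at most $M\kappa^{-1/2}$. It therefore has a unique fixed point in this ball.

All operators used are causal. The same estimates and the same uniqueness thus hold for absolutely continuous functions on any real half-line $t\le t_1$.

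*Step 2: identification with $\Psi$.* Fix $V_0$ and start from the true traces. By (2), $F_--h_0$ and $F_+$ are $O(e^{2bt})$, and $g,h,\theta,k\theta$ are $O(e^{bt})$, together with their derivatives.

Integrate (18) and (19) from $-\infty$ with these given coefficients, using $\mathcal I$. If $t_1$ is sufficiently negative, the coefficients are small on $t\le t_1$. By (11) and (13), iteration then gives a solution with values in $\mathcal W$. The same estimates show that $\{\phi-\phi_0\}_0$, $\langle\psi-\psi_0\rangle_0$ and $\{n\}_0$ are $O(e^{2bt_1})$.

For each real $\omega$, the differential equations have only one solution with the prescribed limit at $-\infty$. So our solution is the one built from $J^\pm$ in Sec. 3.3. That solution is bounded and holomorphic in $\operatorname{Im}\omega>0$; here we use that $J_2^+$ is uniformly close to 1. It therefore has values in $\mathcal A$.

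The corresponding $U$ is a fixed point of $\Gamma$ on $t\le t_1$, with $|U|=O(e^{bt_1/2})$. For sufficiently negative $t_1$ it coincides with the fixed point of Step 1. Both pairs of traces are real analytic, so they agree on all of $\mathbb R$.

*Step 3: the estimates.* We have $\kappa g+h_0=(\kappa\mu+1)(D)(F_--F_+)-f+F_+$. By (10), $\|(\kappa\mu+1)/(\omega+i)\|\le C/\kappa$. With Step 1 this proves (23).

Finally, $\theta_++\mathcal PY$ solves (8) on $\mathbb R$, so it equals $J_1^+/J_2^+$ at $k=k_+(\omega)$. These values include all real $k\le0$. Since $g$ and $Y$ are integrable in time and $g\to0$, the kernels of $\theta_+$ and $\mathcal PY$ tend to zero in $L^1(ds)$ as $t\to+\infty$. ∎

## 4 Transmission coefficients

In this section $J=J^+$ and $\omega=V_0+k^2/2$.

### 4.1 Transmitted mass, momentum and energy

Let $k$ be real, or $k=-iy$ with $y\ge2\kappa$. Then $\omega$ is real and $|\omega|\ge c(\kappa+|k|)^2$. By (23), $\|B\|_0+\|G\|_0\le M(1+|k|/\kappa)$, and integration by parts gives $|\mathcal IB|\le2\|B\|_0/|\omega|$. Hence $m=\mathcal I(B+ig\tilde gm-Gm^2)$ can be solved by contraction on $\Omega$, with
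$$|m|\le\frac{M}{\kappa(\kappa+|k|)},\qquad J_2=\exp\int_{-\infty}^t\big(Gm-\tfrac i2g\tilde g\big)dt'=1+O(M\kappa^{-2}). \tag{24}$$

In particular, for real $t$, $J_2$ has no zero on the real $k$-axis. It has none in $\operatorname{Im}k<0$ for very negative $t$, and it tends to 1 as $k\to\infty$. By the argument principle it never has a zero in $\operatorname{Im}k\le0$. This proves the last statement of the theorem.

For real $k$, integrating (8) gives
$$r(k):=\lim_{t\to\infty}e^{i\omega t}m=\int_{\mathbb R}e^{i\omega t}\big(B+ig\tilde gm-Gm^2\big)dt. \tag{25}$$
By Proposition 3, $r(k)=0$ for $k\le0$.

For real $t$ and $k$, (6) gives $|J_2|^{-2}=1+|m|^2$. As $J_2$ has no zeros, the Schwarz formula yields
$$-\log J_2(t,-iy)=\frac1{2\pi}\int_{\mathbb R}\frac{\log(1+|m(t,k)|^2)}{y-ik}\,dk. \tag{26}$$

On the other hand, for large $y$, (6) gives $\log J_2=\int_0^\infty\bar\Psi m\,dx$, where $m_x=ym+\Psi+\bar\Psi m^2$. Thus
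$$m=-\frac\Psi y-\frac{\Psi_x}{y^2}-\frac{\Psi_{xx}+|\Psi|^2\Psi}{y^3}+\dots$$
If $N(t),P(t),E(t)$ denote the integrals in (3), we obtain
$$-\log J_2=\frac{N(t)}y+\frac{iP(t)-\frac12|g|^2}{y^2}-\frac{2E(t)-2V_0N(t)+\bar gh}{y^3}+O(y^{-4}). \tag{27}$$

For fixed $V_0$ this expansion is uniform in $t\in\mathbb R$. To see this, note that by (23) and Cauchy's estimates all derivatives of $g,h$ are bounded and integrable on $\mathbb R$. Equation (8) has a formal solution in powers of $1/y$. Its coefficients are polynomials, without constant term, in $g,h$, their conjugates and their derivatives.

A sufficiently long truncation solves (8) up to $O(y^{-5})$ in $L^1(dt)$. Its difference from $m$ obeys a linear equation whose coefficient is $-i\omega$ plus a term bounded in $L^1(dt)$. So the difference is uniformly $O(y^{-5})$. Inserting this in (24) proves the uniformity, and shows that the coefficients in (27) converge as $t\to\infty$.

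Now let $t\to\infty$ in (26), using (24) for dominated convergence. The function $r$ decays rapidly by (29) below, and $g,h\to0$. Comparing powers of $y$ gives
$$(N_{II},P_{II},E_{II})=\frac1{2\pi}\int_0^\infty\Big(1,\ k,\ V_0+\frac{k^2}2\Big)\log\big(1+|r(k)|^2\big)\,dk. \tag{28}$$

### 4.2 Upper bound

The bracket in (25) is holomorphic in $\Omega$, and its $L^1$ norm on horizontal lines is at most $M(1+|k|/\kappa)$. Moving the contour to $\operatorname{Im}t=\sigma-2\delta$ gives
$$|r(k)|\le M(1+|k|/\kappa)\,e^{-(\sigma-2\delta)(V_0+k^2/2)}. \tag{29}$$
Put $\ell=V_0^{1-\gamma/3}$, so that $\delta V_0+\log M=o(\ell)$. Each quantity in (28) is then at most $e^{-2\sigma V_0+C\ell}$.

### 4.3 Lower bound

We must exclude that the nonlinear corrections cancel the contribution of the pole at frequencies near $V_0$. We express this contribution by a holomorphic function $\Delta(\omega)$ and evaluate it at one point. We then show that it cannot be small on a long interval.

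**Definition of $\Delta$.** Let $t_*=i\sigma-2\delta$. Let $\Lambda_\pm$ be the path which runs vertically from $t_*$ to $t_*\pm2i\delta$ and then horizontally to $+\infty$. By the mean value property, $|f|\le C[f]_0/\delta$ on the vertical parts. Hence $\int_{\Lambda_\pm}|f|\,|dt|\le C[f]_0$ for holomorphic $f$.

Let $\omega$ lie in the half-disc $H=\{|\omega|\le4V_0,\ \operatorname{Im}\omega\ge0\}$, and take $k=-k_+(\omega)$. Then $|k|\le\sqrt5\,\kappa$, and (23) gives $\int_{\Lambda_\pm}|Q|\,|dt|\le C\log(1/\delta)$. Define solutions of (7) along $\Lambda_\pm$ by
$$Z^\pm(t)=\binom01-\int_t^\infty\begin{pmatrix}e^{i\omega(t'-t)}&0\\0&1\end{pmatrix}Q(t')Z^\pm(t')\,dt'.$$
In each term of the Neumann series, the product of the exponentials is at most $e^{2\delta|\omega|}$. Thus $|Z^\pm|\le Me^{2\delta|\omega|}$. The function
$$\Delta(\omega)=\det\big(Z^+(t_*),Z^-(t_*)\big)$$
is continuous on $H$ and holomorphic inside, and
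$$\log|\Delta(\omega)|\le C\log V_0+4\delta|\omega|. \tag{30}$$

**Relation to $r$.** Let $\omega\in[V_0,2V_0]$, so that $k\ge0$. By (7), $e^{i\omega t}\det(J,Z^\pm)$ is constant along $\Lambda_\pm$. Letting $t\to\infty$ and using (24), its modulus is at most $2|r_\pm|$. Here $r_\pm$ is the integral in (25) taken along $\operatorname{Im}t=\sigma\pm2\delta$.

Shifting contours gives $r_-=r$ and $|r_+|\le Me^{-3\sigma\omega/2}$. We now take the second component at $t_*$ of the identity
$$\Delta\,J=\det(J,Z^-)Z^+-\det(J,Z^+)Z^-.$$
This gives
$$|\Delta(\omega)|\le Me^{4\delta V_0}\big(e^{\sigma\omega}|r(k)|+e^{-\sigma\omega/2}\big). \tag{31}$$

**The value at $\omega=i/\delta$.** Here $k=i\kappa+O(M/\kappa)$. By (23),
$$Q=\begin{pmatrix}0&ih_0\\0&0\end{pmatrix}+O(\kappa^{-1/2})\quad\text{in }L^1(\Lambda_\pm).$$
For the triangular matrix the Neumann series terminates. The error changes $Z^\pm$ by $O(M\kappa^{-1/2})$. Therefore
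$$\Delta(i/\delta)=i\Big(\int_{\Lambda_-}-\int_{\Lambda_+}\Big)e^{-(t-t_*)/\delta}h_0(t)\,dt+o(1).$$
The contour encloses only the pole $i\sigma$, where $h_0$ has residue $-2ie^{\omega_0\sigma}$. Hence
$$|\Delta(i/\delta)|=4\pi e^{\omega_0\sigma-2}+o(1). \tag{32}$$

**Harmonic measure.** Put $y=1/\delta$ and $R=4V_0$. The harmonic measure $\varpi$ of $H$ at $iy$ has density
$$\frac1\pi\Big(\frac y{\omega^2+y^2}-\frac{R^2y}{R^4+\omega^2y^2}\Big)$$
on the diameter, and mass $\frac4\pi\arctan(y/R)$ on the arc. So $\int|\omega|\,d\varpi\le Cy\log V_0$, and the density is at least $cy/V_0^2$ on $[V_0,2V_0]$.

Let $\Sigma=\{\omega\in[V_0,2V_0]:|\Delta(\omega)|<e^{-\ell}\}$. Since $\log|\Delta|$ is subharmonic, (30) and (32) give
$$-C\le\log|\Delta(iy)|\le C\log V_0-\ell\,\varpi(\Sigma).$$
The length of $\Sigma$ therefore satisfies
$$|\Sigma|\le\frac{C\delta V_0^2\log V_0}{\ell}=CV_0^{1-2\gamma/3}\log V_0=o(\ell).$$

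Thus $|\Delta|\ge e^{-\ell}$ on at least half of $[V_0+\ell,V_0+2\ell]$. On this set, (31) gives $|r(k)|\ge e^{-\sigma V_0-C\ell}$. The corresponding values of $k$ exceed 1 and have measure at least $\sqrt\ell/4$. Each quantity in (28) is therefore at least $e^{-2\sigma V_0-C\ell}$.

Since $2\sigma=\pi/(av)$, this proves the theorem with $\eta=\gamma/3$. ∎

## 5 Summary and conclusions

We have shown that the mass, momentum and energy transmitted through a high step decay exponentially with its height, with the common rate $\pi/(av)$. This answers the question raised in [6]. For the parameters used there, $a=1/2$ and $v=0.8$, the rate is $2.5\pi\approx7.85$. The theorem is asymptotic and gives no numerical error bound at the moderate heights simulated in [6].

The law is a nonlinear effect. The wave packet $S$ has a momentum distribution proportional to $\operatorname{sech}^2[\pi(k-v)/2a]$. Under the linear Schrödinger equation only the components with $k>\kappa$ are transmitted, which gives $\log T_N\sim-\pi\sqrt{2V_0}/a$. The binding of the soliton changes this square root into a linear function of $V_0$.

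We have not determined the prefactor of the exponential. Ramps of positive length, and the windows of reflection found for them in [6], are not covered by our result.

## Appendix: The incoming solution

We prove Proposition 1 by the localized energy method of Martel and Merle [18]. Here $V_0$ is fixed and $\|\cdot\|$ is the $H^1$ norm.

**Linear estimate.** Consider
$$\mathcal Lz:=iz_t+\tfrac12z_{xx}-Vz+2|S|^2z+S^2\bar z=q.$$
Fix $c>0$, and let $\|z\|_*=\sup_{t\le-L}e^{-ct}\|z\|$. We claim that for large $L$, every solution with $\|z\|_*<\infty$ satisfies
$$\|z\|_*\le C\|q\|_*, \tag{33}$$
with $C$ independent of $L$.

Let $Y_1=iS$ and $Y_2=S_x$. Let $Y_3,Y_4$ be $\partial_vS,\partial_aS$ with their secular parts removed; these parts are $t$ times combinations of $Y_1,Y_2$. The pairings $p_j=\operatorname{Im}\int\bar Y_jz$ obey a nilpotent linear system with forcing $O(\|q\|+e^{bt/2}\|z\|)$. Hence $|p_j|\le Ce^{ct}(\|q\|_*+\|z\|_*/L)$.

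Take a smooth $\zeta_0$ with values in $[0,1]$, equal to 1 for $x\le-2$ and to 0 for $x\ge-1$. Put $\zeta=\zeta_0(3x/(v|t|))$ and
$$\mathcal Q=\int\Big[\tfrac12|z_x|^2+\Big(V+\frac{a^2+v^2}2\Big)|z|^2-v\zeta\operatorname{Im}\bar zz_x-2|S|^2|z|^2-\operatorname{Re}S^2\bar z^2\Big]dx.$$
For $V=0$ and $\zeta=1$, this form is conserved by the homogeneous equation. Weinstein [19] proved that in that case $\mathcal Q\ge c'\|z\|^2-C\sum p_j^2$ with $c'>0$.

The same inequality holds here for large $L$. Indeed, factoring out the phase $v\int\zeta\,dx$ reduces $\mathcal Q$ to Weinstein's form at rest, up to nonnegative and exponentially small terms.

Since $\zeta$ vanishes near the step and its derivatives are $O(1/|t|)$, we also have $|\mathcal Q'|\le C(\|z\|^2/|t|+\|z\|\|q\|)$. Integration gives
$$\|z\|_*^2\le C\big(\|z\|_*^2/L+\|z\|_*\|q\|_*+\|q\|_*^2\big),$$
which proves (33). A solution with finite norm is obtained by solving with zero data at time $-j$ and letting $j\to\infty$.

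**Existence and uniqueness.** Let $\mathcal E$ be the $C^1$ solution of $-\frac12\mathcal E''+V\mathcal E=\omega_1\mathcal E$ which equals $e^{ik_1x}$ plus a multiple of $e^{-ik_1x}$ for $x<0$, and a multiple of $e^{-ik_+(\omega_1)x}$ for $x>0$. Put
$$S_1=\zeta_0(x)\big(S-c_0e^{ik_1x-i\omega_1t}\big)+c_0e^{-i\omega_1t}\mathcal E(x).$$
Then $\|S_1-S\|=O(e^{bt})$, and $S_1$ solves (1) up to $O(e^{2bt})$ in $H^1$. The largest error is the product of $|S|^2$ with the reflected tail, which has size $e^{bt+ax}=e^{2bt}e^{a(x-vt)}$.

The equation for $z=\Psi-S_1$ is therefore $\mathcal Lz=O(e^{2bt}+e^{bt}\|z\|+\|z\|^2)$. By (33) with $c=2b$, contraction gives a solution $z=O(e^{2bt})$. Conservation of mass and energy extends it to all times. Applying (33) with small $c$ to the difference of two solutions proves uniqueness.

**Regularity.** Replace $S(t)$ and $S_1(t)$ by $S(t+\tau)$ and $S_1(t+\tau)$. The contraction depends analytically on small $\tau$, and by uniqueness its fixed point is $z(t+\tau)$. So $z$ is analytic in $t$, and $\|\partial_t^jz\|=O(e^{2bt})$ for all $j$. The flow of (1) is real analytic on $H^1$, which carries analyticity to all times.

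The equation converts time derivatives into the stated spatial regularity, and gives $\partial_t^jz=O(e^{2bt})$ in $H^2$. Evaluating $S_1$ at $x=0$ now yields (2).

Finally, apply the mass identity for $z$ with bounded approximations of the weight $x^2$, and integrate from $-\infty$. This gives $\|xz\|_{L^2}=O(|t|e^{2bt})$. For later times, $\frac d{dt}\|x\Psi\|_{L^2}\le\|\Psi_x\|_{L^2}$. These bounds imply the statements about $L^1$. ∎
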